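\documentclass[a4paper,11pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{Which Collisions Can Be Crossed? Multiple Collisions in the Planar $N$-Body Problem Are Never Regularizable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the continuation of solutions of the Newtonian $N$-body problem through a collision. A binary collision can be crossed in a way that depends continuously on the initial data. On the line, the same is true of triple collision for some exceptional masses.

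We prove that the plane has no such exception. For every $N$, all positive masses and every solution in which three or more bodies meet, no continuation is stable in both directions of time. The result covers total and partial collisions and makes no assumption on the central configurations. The obstruction is topological. We construct nearby solutions that avoid the collision by a full turn of the cluster, clockwise or anticlockwise, and we show that these two turns cannot be exchanged by crossing binary collisions.
\end{abstract}

\section{Introduction}

A solution of Newton's equations stops at a collision. Levi-Civita \cite{LC} and Sundman \cite{Su} showed that, when only two bodies meet, it has a natural continuation, which is the limit of the solutions that narrowly miss the collision. This fact underlies most global studies of the $N$-body problem. A classical question is which other collisions admit such a continuation.

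In this work we answer the question in the plane: no collision of three or more bodies does.

\paragraph{Model.}
We consider bodies with masses $m_1,\dots,m_N>0$ and positions $q=(q_1,\dots,q_N)\in\C^N$. With the inner product $\langle x,y\rangle=\sum_i m_i\,\mathrm{Re}(x_i\bar y_i)$, their motion is given by
\begin{equation}\label{eq:newton}
\ddot q=\nabla U(q),\qquad U(q)=\sum_{i<j}\frac{m_im_j}{|q_i-q_j|},
\end{equation}
outside the set $\Delta$ where two positions coincide. Suppose that a solution reaches $\Delta$ and is continued by a solution leaving $\Delta$. We call the resulting path regularizable if nearby solutions follow it through the collision, both forwards and backwards in time (Definition~\ref{def:stable}). This is necessary for the motion to extend to a flow in which positions depend continuously on time and initial data.

\paragraph{Related literature.}
Siegel \cite{Si} proved that a triple collision solution has in general no real analytic continuation. Easton \cite{Ea} introduced a topological notion of regularization, based on the behaviour of nearby solutions. In that sense McGehee \cite{MG} proved that the collinear triple collision is not regularizable for some masses, and Sim\'o \cite{Sim} found masses for which it is. Simultaneous binary collisions can be regularized continuously \cite{SL,EB}, although with limited smoothness \cite{MS}.

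The closest earlier works concern the planar three-body problem near triple collision \cite{Wa,Mo83,Mo89,SS}. They study the connections between the Euler and Lagrange equilibria on the collision manifold, and they show how nearby solutions are scattered. This approach uses the list of central configurations and their spectra. For a large number of bodies no such list is available, and central configurations may be degenerate.

\paragraph{Our contribution.}
Our argument does not use the connections on the collision manifold. To the best of our knowledge, it gives the first result that holds for every multiple collision and all masses. The new content lies mainly in clusters of four or more bodies and in partial collisions.
\begin{enumerate}
\item[$i)$] We show that every collision can be bypassed by solutions in which each cluster makes a full turn, in either direction (Proposition~\ref{prop:bypass}).
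\item[$ii)$] We prove that a continuation which is stable forwards in time must strictly increase the potential of the limiting shape of every cluster of at least three bodies (Theorem~\ref{theo:strict}).
\item[$iii)$] We deduce that no planar collision of three or more bodies is regularizable (Theorem~\ref{theo:main}).
\end{enumerate}
Several tools are borrowed. The use of almost parabolic homographic solutions to pass a collision appears in \cite{Mo89}. The covering of Section~\ref{sec:top} is Lema\^itre's \cite{Le}; see also \cite{MM13}. Our convergence argument is that of Haraux and Jendoubi \cite{HJ}, and the \L ojasiewicz inequality was applied to collisions in \cite{MM25}.

\paragraph{Organization of the paper.}
Section~\ref{sec:model} gives the definitions and the asymptotics at a collision. Section~\ref{sec:near} constructs the bypassing solutions, and Section~\ref{sec:top} the invariant that distinguishes them. The main results are in Section~\ref{sec:main}. After a discussion in Section~\ref{sec:disc}, all proofs are gathered in Section~\ref{sec:proofs}.

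\section{Mathematical model}\label{sec:model}

Section~\ref{sub:def} defines regularizability. Section~\ref{sub:coll} describes collision solutions and the size of the set that they form.

\subsection{Model and definitions}\label{sub:def}

A \emph{state} is a pair $(q,\dot q)$ with $q\notin\Delta$. A \emph{solution} is always a classical one, without collision. The \emph{clusters} of a configuration are the classes of the relation $q_i=q_j$. A collision is \emph{simple} if exactly one pair of bodies coincides.

We use Levi-Civita's theorem in the following form \cite{LC,SM}. Near a simple collision of the bodies $i,j$, set $q_i-q_j=w^2$ and $\dd t=|w|^2\dd\vartheta$, and add the energy of the pair to the unknowns. The equations become real analytic, and every solution tending to this collision extends through it, with $\dd w/\dd\vartheta\ne0$. We call \emph{LC solution} a solution continued in this way through its simple collisions. The theorem has three standard consequences.
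\begin{itemize}
\item If an LC solution is defined on $[t_0,t_1]$, with no collision at $t_0$ or $t_1$, then so are the LC solutions with nearby initial states. The final state is a local analytic diffeomorphism of the initial state.
\item The positions, and the variable $w$ near each collision, are continuous in time and initial state.
\item At a simple collision, $|\dot q|^2$ is integrable. The energy of the colliding pair and the derivative of its squared distance are continuous.
\end{itemize}

\begin{definition}\label{def:stable}
A \emph{passage} is a continuous path $\gamma:[-T,T]\to\C^N$ such that $\gamma(0)\in\Delta$ and $\gamma$ is a solution on $[-T,0)$ and on $(0,T]$. Let $z_0$ be its state at time $-T$.

The passage is \emph{forward stable} if, for every $\eta>0$, there is a neighbourhood of $z_0$ with the following property: every solution $q$ whose state at time $-T$ lies in this neighbourhood satisfies $|q(t)-\gamma(t)|\le\eta$ for all $t\in[-T,T]$ at which it is defined.

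The passage is \emph{regularizable} if both $\gamma(t)$ and $\gamma(-t)$ are forward stable.
\end{definition}

Only continuity at the single path $\gamma$ is required. In the sequel, $C$ denotes a positive constant that may vary between occurrences.

\subsection{Behaviour at a collision}\label{sub:coll}

Let $K$ be a set of at least two bodies, with centre of mass $y_K$ and potential $U_K$. The relative positions $x^K=(q_i-y_K)_{i\in K}$ belong to $X_K=\{x\in\C^K:\sum m_ix_i=0\}$ and satisfy
\begin{equation}\label{eq:cluster}
\ddot x^K=\nabla U_K(x^K)+g^K.
\end{equation}
The term $g^K$ is a smooth function of the positions. It is bounded as long as the other bodies stay away from $K$. For $t\neq0$ of either sign, put
\[
s=\log|t|,\qquad \xi^K=|t|^{-2/3}x^K,\qquad W_K(\xi)=U_K(\xi)+\tfrac19|\xi|^2 .
\]
Write $'=\dd/\dd s$ and drop the index $K$ when it is fixed. Then \eqref{eq:cluster} becomes
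\begin{equation}\label{eq:damped}
\xi''+\tfrac13\xi'=\nabla W(\xi)+G,\qquad G=e^{4s/3}g .
\end{equation}
The critical points of $W$ are the central configurations, normalized by $\nabla U(c)=-\frac29c$. We set $\cE=\frac12|\xi'|^2-W(\xi)$. If $|G|\le C_0e^s$, then $\cE'\le-\frac16|\xi'|^2+\frac32|G|^2$ gives
\begin{equation}\label{eq:mono}
\cE(s_2)+\frac16\int_{s_1}^{s_2}|\xi'|^2\,\dd s\le\cE(s_1)+C_0^2e^{2s_2},\qquad s_1\le s_2 .
\end{equation}

The next two results are classical in most of their content \cite{PS,Sp,MG86,Sa}. We prove them because we need them for LC solutions and for arbitrary central configurations.

\begin{proposition}\label{prop:asym}
Let $q$ be a bounded LC solution on $[t_0,0)$.
\begin{enumerate}[label=(\alph*)]
\item $q(t)$ has a limit $q^*$ as $t\to0$.
\item There is no collision for $t<0$ close to $0$. For each cluster $K$ of $q^*$ with $|K|\ge2$, there is a critical point $c_K$ of $W_K$ such that $(\xi^K,(\xi^K)')\to(c_K,0)$.
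\end{enumerate}
\end{proposition}

Thus each cluster $K$ of a passage, with $|K|\ge2$, has an incoming shape $c_K^-$ and an outgoing shape $c_K^+$.

\begin{proposition}\label{prop:dim}
Let $E_1$ be the set of states whose solution ends in a collision, and $E_2$ the set of those for which this collision is not simple. Then $E_1$ and $E_2$ have Hausdorff dimension at most $4N-1$ and $4N-2$, respectively.
\end{proposition}

\section{Solutions passing near a collision}\label{sec:near}

Section~\ref{sub:bypass} constructs solutions that avoid a given collision. Section~\ref{sub:exit} follows them after the encounter, when the passage is forward stable.

\subsection{Parabolic bypasses}\label{sub:bypass}

Define two parabolas by
\[
\zeta_\pm(t)=(a\pm i)^2,\qquad t=a^3+3a,\qquad a\in\R .
\]
They solve $\ddot\zeta=-\frac29\zeta/|\zeta|^3$. Hence $\zeta_\pm(t)c$ solves $\ddot x=\nabla U_K(x)$ for every critical point $c$ of $W_K$. In the rescaled variables, this solution satisfies
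\begin{equation}\label{eq:parab}
|\xi-c|+|\xi'|=O(|t|^{-1/3})\qquad\text{as }|t|\to\infty .
\end{equation}
As $t$ runs through $\R$, the argument of $\zeta_\pm$ changes by $\mp2\pi$.

\begin{proposition}\label{prop:bypass}
Let $\gamma$ be a passage and $\eta>0$. There exist $\delta_0,M_0>0$ with the following property. For every $M\ge M_0$, each sign $\pm$ and all small $\eps>0$, there is a solution $q_\eps$ on $[-T,M\eps]$ such that, for every cluster $K$ with $|K|\ge 2$:
\begin{enumerate}[label=(\alph*)]
\item the state of $q_\eps$ at time $-T$ tends to $z_0$ as $\eps\to0$;
\item $|\xi_\eps^K-c_K^-|<\eta$ for $-\delta_0\le t\le-M\eps$;
\item $\eps^{-2/3}x^K_\eps(\eps t)\to\zeta_\pm(t)c_K^-$ in $C^1([-M,M])$.
\end{enumerate}
\end{proposition}

\subsection{The outgoing shape}\label{sub:exit}

A bypassing solution leaves the encounter with a shape close to $c_K^-$. By \eqref{eq:mono}, it can only move on to shapes with a larger value of $W$. If the final value is the same, it cannot move at all.

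\begin{proposition}\label{prop:exit}
Let $\gamma$ be a forward stable passage, $K$ a cluster with $|K|\ge2$, and $c=c_K^-$.
\begin{enumerate}[label=(\alph*)]
\item We have $W(c_K^+)\ge W(c)$.
\item Assume equality, and let $\eta>0$. There is $\delta\in(0,T)$ with the following property. For every large $M$ and each sign, there are numbers $\eps_n\to0$ and solutions $q_n$ on $[-T,T]$, with initial states tending to $z_0$, such that
\[
|\xi_n^K-c|<\eta\quad\text{for }M\eps_n\le|t|\le\delta,
\]
and $\eps_n^{-2/3}x_n^K(\eps_nt)\to\zeta_\pm(t)c$ uniformly on $[-M,M]$.
\end{enumerate}
\end{proposition}

\section{A topological invariant}\label{sec:top}

Fix three bodies, labelled $1,2,3$, and put $b(q)=(q_1-q_2,\,q_2-q_3)\in\C^2$. Call $(b_1,b_2)$ \emph{regular} if $b_1b_2(b_1+b_2)\neq0$. Consider the map
\[
\pi:\C^2\to\C^2,\qquad\pi(u,v)=\big((u^2-v^2)^2,\;4u^2v^2\big).
\]
If $b=\pi(u,v)$, then $b_1+b_2=(u^2+v^2)^2$. Thus all three mutual differences are squares. The preimages of a regular point are obtained by choosing four square roots:
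\begin{equation}\label{eq:roots}
\alpha^2=b_1,\qquad\beta^2=b_1+b_2,\qquad u^2=\tfrac12(\beta+\alpha),\qquad v^2=\tfrac12(\beta-\alpha).
\end{equation}
Hence $\pi$ is a covering with $16$ sheets over the regular points.

The map $\pi$ is homogeneous of degree four, so a full turn of the triangle multiplies $(u,v)$ by $i$ or $-i$, according to its direction. On the other hand, the sheet reached by a solution does not change when the solution is deformed across a binary collision. This leads to the following result.

\begin{proposition}\label{prop:sheet}
Let $\gamma$ be a forward stable passage and $\delta\in(0,T)$. Let $\cV$ be a convex open set of regular points containing $b(\gamma(-\delta))$ and $b(\gamma(\delta))$, and let $\widetilde\cV$ be a sheet over $\cV$.

There is a ball $B$ centred at $z_0$ with the following property. For a solution $q$ on $[-T,\delta]$ with initial state in $B$, lift $b(q(t))$, $-\delta\le t\le\delta$, starting in $\widetilde\cV$. Then the lift ends in a sheet over $\cV$ that does not depend on $q$.
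\end{proposition}

\section{Non-regularizability of multiple collisions}\label{sec:main}

In the equality case of Proposition~\ref{prop:exit}, the two bypasses end on different sheets, contrary to Proposition~\ref{prop:sheet}. We obtain the following statement.

\begin{theo}\label{theo:strict}
If a passage is forward stable, then $W_K(c_K^+)>W_K(c_K^-)$ for every cluster $K$ with $|K|\ge3$.
\end{theo}

Reversing time exchanges $c_K^+$ and $c_K^-$. The main result follows at once.

\begin{theo}\label{theo:main}
For every $N\ge3$ and all positive masses, no passage of the planar $N$-body problem in which at least three bodies meet at one point is regularizable.
\end{theo}

For the simplest collisions, stability already fails in one direction of time. The theorem also applies in space to collisions that take place in a plane.

\begin{corollary}\label{coro}
Let $N\ge3$, with arbitrary positive masses.
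\begin{enumerate}[label=(\alph*)]
\item A planar passage whose incoming branch is a homothetic total collapse is not forward stable.
\item Consider a passage of the problem in $\R^3$ whose incoming branch lies in a fixed plane. If at least three bodies meet at one point, it is not regularizable. In particular, no triple collision of the spatial three-body problem is regularizable.
\end{enumerate}
\end{corollary}

\begin{remark}[Comparison with block regularization]
For a total collision, let $I$ be the moment of inertia about the centre of mass, and take $\{I\le\rho_0^2\}$ as a block, with $\rho_0$ small. Suppose that the map from entry states to exit states extends to a homeomorphism between neighbourhoods of the entry and exit states of $\gamma$, as in \cite{Ea}. Then $\gamma$ is regularizable in our sense. Indeed, $\ddot I\ge I^{-1/2}/C$ in the block, so a solution visits $\{I\le\rho^2\}$ during a single interval, of length $O(\rho^{3/2})$. Before and after this interval, nearby crossing solutions follow $\gamma$. These solutions are dense by Propositions~\ref{prop:asym} and~\ref{prop:dim}. Theorem~\ref{theo:main} therefore excludes block regularization of a total collision of three or more bodies.
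\end{remark}

\section{Conclusion and discussion}\label{sec:disc}

We have shown that the planar flow can be continued only through collisions made of pairs. In particular, the exceptional masses of the collinear problem cease to be exceptional when the bodies may leave the line.

Three questions are not settled here. First, we do not treat general collisions in $\R^3$, where a non-planar central configuration has no parabolic bypass and our covering is not available. Second, we exclude stability in both directions of time; stability in one direction is excluded only when $W_K(c_K^+)\le W_K(c_K^-)$. Third, we do not prove that nearby solutions can leave the encounter with arbitrarily large velocities, as they do in the examples of \cite{MG}.

\section{Proofs}\label{sec:proofs}

\subsection{Technical results}

We use the \L ojasiewicz inequality \cite{Lo}: if $c$ is a critical point of the analytic function $W$, there is $\theta\in(0,\frac12]$ such that $|W-W(c)|^{1-\theta}\le C|\nabla W|$ near $c$.

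\begin{lemma}\label{lem:trap}
Let $c$ be a critical point of $W$, and let $C_0,\eta>0$. There is $\eta'>0$ with the following property. Let $\xi$ solve the equation in \eqref{eq:damped} on $[s_1,s_2]$, with
\[
|G|\le C_0e^s,\qquad e^{s_2}\le\eta',\qquad|\cE+W(c)|\le\eta'\quad\text{on }[s_1,s_2].
\]
If $|\xi-c|+|\xi'|\le\eta'$ at one point $s_0$, then $|\xi-c|+|\xi'|<\eta$ on $[s_1,s_2]$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Let $J$ be the component of $\{s:|\xi-c|+|\xi'|\le\eta\}$ containing $s_0$. On $J$ we have $|\xi''|\le C$, and $\int_J|\xi'|^2\le C\eta'$ by \eqref{eq:mono}. If $|\xi'|$ reaches a value $\mu>2\eta'$ on $J$, it exceeds $\mu/2$ during a time at least $\mu/C$. Thus $\mu^3\le C\eta'$, and
\begin{equation}\label{eq:speed}
\sup_J|\xi'|\le C(\eta')^{1/3}.
\end{equation}
Define
\[
L=\cE+W(c)-k_1\langle\nabla W(\xi),\xi'\rangle-k_2e^{2s},\qquad D=|\xi'|+|\nabla W(\xi)|+e^s .
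\]
On $J$, equation \eqref{eq:damped} gives
\[
L'\le-\tfrac16|\xi'|^2+\tfrac32|G|^2-k_1|\nabla W|^2+Ck_1\big(|\xi'|^2+|\nabla W|(|\xi'|+|G|)\big)-2k_2e^{2s}.
\]
Choosing $k_1$ small and then $k_2$ large, we get $L'\le-D^2/C$. Also $|L|\le|W(\xi)-W(c)|+CD^2$, so that $|L|^{1-\theta}\le CD$. The function $L$ vanishes at most once, and elsewhere
\[
\big(\mathrm{sgn}(L)|L|^\theta\big)'\le-D/C .
\]
By \eqref{eq:speed} and the assumptions, $|L|\le C(\eta')^{1/3}$ on $J$. Hence $\int_J|\xi'|\le C(\eta')^{\theta/3}$. For small $\eta'$ it follows that $|\xi-c|+|\xi'|<\eta$ on $J$, and therefore $J=[s_1,s_2]$.
\end{proof}

\paragraph{Coordinates near a collision.}
Fix a partition of the bodies into clusters. For $t<0$, use the time $\tau=-\log|t|$ and the vector $Y\in\R^{4N}$ formed by:
\begin{itemize}
\item $(\xi^K,\partial_\tau\xi^K)$ for each cluster with $|K|\ge2$;
\item $(y_K,\dot y_K)$ for every cluster.
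\end{itemize}
For fixed $\tau$, these are linear coordinates on the set of states. Let $F$ be the vector field given by
\[
\partial_\tau^2\xi^K=\tfrac13\partial_\tau\xi^K+\nabla W_K(\xi^K)
\]
on the first group of variables, and by zero on the second. Let $p$ be a zero of $F$, with components $(c_K,0)$ and with distinct positions $y_K$. Near $p$, Newton's equations read $\partial_\tau Y=F(Y)+O(e^{-\tau})$, where the remainder is $O(e^{-\tau})$ in the $C^1$ norm with respect to $Y$.

Let $\Lambda=DF(p)$. Let $P_+$ be its spectral projection onto the eigenvalues with positive real part, and $P_-=\mathrm{Id}-P_+$. Fix $\lambda\in(0,\frac13)$ smaller than all these positive real parts. There are $C_1,\nu>0$ such that
\begin{equation}\label{eq:dich}
\|e^{-\tau\Lambda}P_+\|\le C_1e^{-(\lambda+\nu)\tau},\qquad\|e^{\tau\Lambda}P_-\|\le C_1e^{(\lambda-\nu)\tau},\qquad\tau\ge0 .
\end{equation}
Write the equations as
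\begin{equation}\label{eq:Y}
\partial_\tau Y=\Lambda(Y-p)+R(\tau,Y).
\end{equation}
Choose $r_0$ small and $\tau_0$ large so that, for $\tau\ge\tau_0$, the map $R(\tau,\cdot)$ is Lipschitz on $\{|Y-p|\le2r_0\}$ with constant at most $\nu/(4C_1)$. We may decrease $r_0$ and increase $\tau_0$ freely.

\begin{lemma}\label{lem:rank}
Each cluster of two bodies contributes at least $2$ to the rank of $P_+$. Each larger cluster contributes at least $3$.
\end{lemma}

\begin{proof}
An eigenvalue $\kappa$ of the Hessian of $W_K$ at $c=c_K$ gives the eigenvalues $\mu$ of $\Lambda$ with $\mu^2-\mu/3=\kappa$. One of them is positive if $\kappa\ge0$. By homogeneity and rotation invariance, $c$ and $ic$ are eigenvectors of the Hessian, with eigenvalues $\frac23$ and $0$.

If $|K|\ge3$, their orthogonal complement in $X_K$ is a nonzero complex subspace, invariant under the Hessian. For $e\ne0$ in this subspace,
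\[
D^2U_K(c)(e,e)+D^2U_K(c)(ie,ie)=\sum_{j<k}m_jm_k\frac{|e_j-e_k|^2}{|c_j-c_k|^3}>0 .
\]
The Hessian of $W_K$ therefore has a further positive eigenvalue.
\end{proof}

\subsection{Proofs of Section~\ref{sec:model}}

\subsubsection{Proof of Proposition~\ref{prop:asym}}

\paragraph{Point $(a)$.}
This is von Zeipel's argument \cite{MG86}. The total energy $H$ is constant, and the second derivative of $|q|^2$ equals $|\dot q|^2+2H\ge2H$. Since $q$ is bounded, $|q|^2$ has a finite limit. The set $\Omega$ of limit points of $q$ thus lies on a sphere.

Choose $q^*\in\Omega$ with the largest number of clusters. Let $\Pi$ be the projection that replaces each body by the centre of mass of its cluster in $q^*$. Take a closed ball of small radius $\rho$ centred at $q^*$. In this ball the clusters stay apart, so $\Pi\ddot q$ is bounded. By maximality, every point of $\Omega$ in the ball is fixed by $\Pi$.

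Suppose that $\Omega\ne\{q^*\}$. For small $\rho$, there are time intervals shrinking to $0$ on which $q$ stays in the ball, starts at points tending to $q^*$, and ends on the boundary. On these intervals $q-\Pi q\to0$, and $\Pi q$ differs from an affine function of time by $o(1)$. Hence $\Omega$ contains a segment of length $\rho$, which is impossible on a sphere.

\paragraph{Point $(b)$.}
Fix a cluster $K$ with $|K|\ge 2$ and increase $t_0$ so that $g=g^K$ is bounded. Write
\[
x=x^K,\qquad r=|x|,\qquad I=r^2,\qquad h=\tfrac12|\dot x|^2-U_K(x).
\]
The functions $h$ and $\dot I$ are locally absolutely continuous, also across simple collisions, and
\begin{equation}\label{eq:LJ}
\dot h=\langle g,\dot x\rangle,\qquad\ddot I=|\dot x|^2+2h+2\langle x,g\rangle=2U_K(x)+4h+2\langle x,g\rangle .
\end{equation}

\emph{Step 1: the energy is bounded.} Put $k(t)=\int_{t_0}^t|\dot x|^2$. Then $|h|\le C+C\sqrt k$ and $\dot I\ge k-C-C\sqrt k$. If $k$ were unbounded, $\dot I$ would tend to $+\infty$, which contradicts $I\ge0$ and $I\to0$. So $k$ and $h$ are bounded.

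\emph{Step 2: the size of the cluster.} Since $U_K(x)\ge1/(Cr)$, equation \eqref{eq:LJ} gives $\ddot I\ge1/(Cr)$ near $0$. Thus $I$ is strictly convex and tends to $0$, so that $r>0$ and $\dot r<0$. Multiply this inequality by $\dot I$ and integrate from $t$ to $0$. We obtain $\dot I^2\ge r/C$, that is, $r\dot r^2\ge1/C$. Moreover,
\[
\frac{\dd}{\dd t}(r\dot r^2)=\dot r(\ddot I-\dot r^2)=-|\dot r|\big(|\dot x|^2-\dot r^2\big)+O(|\dot r|).
\]
As $\dot r$ is integrable, $r\dot r^2$ has a finite positive limit, and $|\dot r|(|\dot x|^2-\dot r^2)$ is integrable. Consequently, for some $\ell>0$,
\[
r\sim\ell|t|^{2/3},\qquad\dot r\sim-\tfrac23\ell|t|^{-1/3},\qquad\int^0|t|^{-1/3}\big(|\dot x|^2-\dot r^2\big)\,\dd t<\infty .
\]

\emph{Step 3: the shape stays away from collisions.} The last display says that $|\xi|\to\ell$, that the radial part of $\xi'$ tends to $0$, and that its tangential part is square integrable near $s=-\infty$. Hence $\int_{s-1}^s|\xi'|^2\to0$, and the oscillation of $\xi$ on $[s-1,s]$ tends to $0$. The definition of $h$ reads
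\[
U_K(\xi)=\tfrac12|\xi'+\tfrac23\xi|^2-|t|^{2/3}h .
\]
So each such interval contains a point where $U_K(\xi)\le C$. It follows that $\xi$ eventually remains in a compact set without collisions. The same identity then bounds $\xi'$, and \eqref{eq:damped} bounds $\xi''$. Therefore $\xi'\to0$.

\emph{Step 4: convergence.} Let $c$ be a limit point of $\xi$. The corresponding time translates of $\xi$ converge to a constant solution of \eqref{eq:damped} with $G=0$, so $\nabla W(c)=0$. By \eqref{eq:mono}, the bounded function $\cE$ has a limit as $s\to-\infty$, and this limit is $-W(c)$. Lemma~\ref{lem:trap}, applied on $[s_1,s_2]$ with $s_2$ very negative and $s_1\to-\infty$, shows that $(\xi,\xi')\to(c,0)$. \qed

\subsubsection{Proof of Proposition~\ref{prop:dim}}

Fix $p$ as above and $\tau_1\ge\tau_0$. Let $\mathcal S(p,\tau_1)$ be the set of values $Y(\tau_1)$ of the solutions of \eqref{eq:Y} that satisfy $|Y-p|\le r_0$ for all $\tau\ge\tau_1$. Take two such solutions. Let $D$ be their difference and $\varrho$ the difference of their remainders. Since $D$ is bounded,
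\[
D(\tau)=e^{(\tau-\tau_1)\Lambda}P_-D(\tau_1)+\int_{\tau_1}^\tau e^{(\tau-\sigma)\Lambda}P_-\varrho\,\dd\sigma-\int_\tau^\infty e^{(\tau-\sigma)\Lambda}P_+\varrho\,\dd\sigma .
\]
For the norm $\|D\|=\sup_{\tau\ge\tau_1}e^{-\lambda(\tau-\tau_1)}|D(\tau)|$, the bounds \eqref{eq:dich} give
\[
\|D\|\le C_1|P_-D(\tau_1)|+\tfrac12\|D\| .
\]
Thus $|D(\tau_1)|\le2C_1|P_-D(\tau_1)|$, and $\mathcal S(p,\tau_1)$ is a Lipschitz image of a subset of the range of $P_-$.

Now consider a solution ending in a collision, and translate time so that it occurs at $t=0$. The centres $y_K$ have bounded accelerations. Together with Proposition~\ref{prop:asym}, this shows that $Y$ converges to a zero of $F$ of the above form. For each partition, these zeros are covered by countably many open balls of centre $p$ and radius $r_0(p)$. Hence the solution meets one of countably many sets $\mathcal S(p,\tau_1)$, with $\tau_1$ an integer.

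The flow is smooth, so the union of the orbits through $\mathcal S(p,\tau_1)$ has dimension at most $4N-\operatorname{rank}P_++1$. By Lemma~\ref{lem:rank}, the rank is at least $2$, and it is at least $3$ if the collision is not simple. \qed

\subsubsection{A consequence of forward stability}

\begin{lemma}\label{lem:good}
Let $\gamma$ be forward stable and $\delta\in(0,T)$. For every small ball $B$ centred at $z_0$:
\begin{enumerate}[label=(\alph*)]
\item the solution with initial state $z$ exists on $[-T,T]$ for every $z\in B\setminus E_1$;
\item the set $B'$ of states in $B$ whose LC solution exists on $[-T,\delta]$ is open and connected.
\end{enumerate}
Moreover, LC solutions satisfy the estimate of Definition~\ref{def:stable}.
\end{lemma}

\begin{proof}
The set $E_1$ is null. An LC solution on a compact interval is therefore a limit of solutions without collision, which proves the last assertion.

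Consider a maximal solution, classical or LC, that starts in $B$ and ends at a time $t^*\le T$. It is bounded, so it has a limit by Proposition~\ref{prop:asym}. This limit lies in $\Delta$, since otherwise the solution could be continued. This proves (a).

For an LC solution, the final collision is not simple, and there is no collision just before it. Its state at some rational time thus belongs to $E_2$. The LC flow is a local diffeomorphism, so $B\setminus B'$ has dimension at most $4N-2$. The set $B'$ is open, because positions at time $\delta$ are close to $\gamma(\delta)\notin\Delta$.

Finally, the projection of $B\setminus B'$ onto any hyperplane is null. Given two points of $B'$, almost every small translate of the segment joining them therefore lies in $B'$. So $B'$ is connected.
\end{proof}

\subsection{Proofs of Section~\ref{sec:near}}

\subsubsection{Proof of Proposition~\ref{prop:bypass}}

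Let $Y_0(\tau)$ describe the incoming branch of $\gamma$, and let $p$ be its limit. Take $r_0<\eta/2$ and $\tau_0$ such that $|Y_0-p|\le r_0$ for $\tau\ge\tau_0$. Put $\delta_0=e^{-\tau_0}$.

Let $\widehat Y(\tau)$ describe the solutions $x^K=\zeta_\pm(t)c_K^-$ for $t<0$, with the components $(y_K,\dot y_K)$ frozen at their values in $p$. Then $\partial_\tau\widehat Y=F(\widehat Y)$. By \eqref{eq:parab}, the function
\[
D_\infty(\tau)=\widehat Y(\tau-\log M)-p,\qquad\tau\le0,
\]
satisfies $|D_\infty(\tau)|\le CM^{-1/3}e^{\tau/3}$. Put $d=P_+D_\infty(0)$. Choose $M_0$ so that, for $M\ge M_0$, we have $C_1|d|\le r_0/2$ and $|D_\infty(\tau)|\le r_0e^{\lambda\tau}$.

Let $\tau_1=-\log(M\eps)$ and $\varrho(\sigma,D)=R(\sigma,Y_0(\sigma)+D)-R(\sigma,Y_0(\sigma))$. On $[\tau_0,\tau_1]$, consider the equation
\begin{equation}\label{eq:fix}
\begin{split}
D(\tau)=e^{(\tau-\tau_1)\Lambda}d&+\int_{\tau_0}^\tau e^{(\tau-\sigma)\Lambda}P_-\varrho(\sigma,D(\sigma))\,\dd\sigma\\
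&-\int_\tau^{\tau_1}e^{(\tau-\sigma)\Lambda}P_+\varrho(\sigma,D(\sigma))\,\dd\sigma .
\end{split}
\end{equation}
By \eqref{eq:dich}, the right-hand side is a contraction, with constant $\frac12$, of the ball
\[
\sup_\tau e^{\lambda(\tau_1-\tau)}|D(\tau)|\le r_0 .
\]
Its fixed point gives a solution $Y_0+D$ of \eqref{eq:Y}, which defines $q_\eps$ on $[-\delta_0,-M\eps]$. Point (b) holds because $|Y_0+D-p|\le2r_0$. Since $|D(\tau_0)|\le r_0e^{-\lambda(\tau_1-\tau_0)}\to0$, continuous dependence extends $q_\eps$ back to time $-T$ and gives (a).

The translates $D(\tau_1+\cdot)$ are uniformly Lipschitz and bounded by $r_0e^{\lambda\tau}$. Every limit as $\eps\to0$ solves \eqref{eq:fix} on $(-\infty,0]$, with $\tau_0=-\infty$, $\tau_1=0$ and $\varrho(D)=F(p+D)-\Lambda D$. This equation is again a contraction in the same ball. By variation of constants, $D_\infty$ solves it. Hence $D(\tau_1)\to D_\infty(0)$.

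In other words, the state of $\eps^{-2/3}x_\eps^K(\eps t)$ at $t=-M$ converges to that of $\zeta_\pm(t)c_K^-$. This rescaled path solves \eqref{eq:cluster} with a forcing $O(\eps^{4/3})$, as long as the clusters stay apart. Their centres move by $O(\eps)$ during the time considered, and $\zeta_\pm c_K^-$ has no collision. Continuous dependence on $[-M,M]$ gives (c). \qed

\subsubsection{Proof of Proposition~\ref{prop:exit}}

By forward stability, there are $\delta_1\in(0,\min(1,T))$ and $C_0$ such that $|G|\le C_0e^s$ for $0<|t|\le\delta_1$, for all solutions starting near $z_0$.

Apply Proposition~\ref{prop:bypass} along a sequence $\eps_n\to0$. Perturb each initial state so slightly that (a)--(c) persist, and so that it lies outside $E_1$. By Lemma~\ref{lem:good}, the resulting solutions $q_n$ exist on $[-T,T]$. They converge uniformly to $\gamma$. By Newton's equations, their velocities converge too, at every time in $(0,T)$.

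Let $\cE_n[t]$ and $\cE_\gamma[t]$ denote the value of $\cE$ at the physical time $t>0$. For fixed $M$ and $\delta\le\delta_1$,
\[
\cE_n[M\eps_n]\to e(M),\qquad\cE_n[\delta]\to\cE_\gamma[\delta].
\]
Here $e(M)\to-W(c)$ as $M\to\infty$, by \eqref{eq:parab}, and $\cE_\gamma[\delta]\to-W(c_K^+)$ as $\delta\to0$. For $M\eps_n\le t\le\delta$, inequality \eqref{eq:mono} gives
\begin{equation}\label{eq:sandwich}
\cE_n[\delta]-C_0^2\delta^2\le\cE_n[t]\le\cE_n[M\eps_n]+C_0^2\delta^2 .
\end{equation}
Letting $n\to\infty$, then $M\to\infty$ and $\delta\to0$, we get (a).

Assume now that $W(c_K^+)=W(c)$, and let $\eta'$ be given by Lemma~\ref{lem:trap}. Choose $\delta\le\min(\delta_0,\delta_1,\eta')$ such that
\[
|\cE_\gamma[\delta]+W(c)|+C_0^2\delta^2<\eta'/2 .
\]
Take $M$ so large that $|e(M)+W(c)|<\eta'/2$, and that the quantity in \eqref{eq:parab} is smaller than $\eta'$ at $t=M$. For large $n$, \eqref{eq:sandwich} shows that $|\cE_n+W(c)|\le\eta'$ on $[M\eps_n,\delta]$. Also $|\xi_n-c|+|\xi_n'|\le\eta'$ at $t=M\eps_n$. Lemma~\ref{lem:trap} yields $|\xi_n-c|<\eta$ on $[M\eps_n,\delta]$. The other assertions come from Proposition~\ref{prop:bypass}. \qed

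\subsection{Proof of Proposition~\ref{prop:sheet}}

Take $B$ as in Lemma~\ref{lem:good}, so small that $b(q(\pm\delta))\in\cV$ for all LC solutions starting in $B'$. We define a lift of $b(q(t))$ for each of these LC solutions.

Where $b(q(t))$ is regular, the lift is given by the covering. At the remaining times, exactly one pair among the bodies $1,2,3$ collides. Let $w$ be its Levi-Civita variable.
\begin{itemize}
\item If $b_1=w^2$, use \eqref{eq:roots} with $\alpha=\pm w$. The other three square roots are roots of nonzero numbers.
\item If $b_1+b_2=w^2$, use \eqref{eq:roots} with $\beta=\pm w$. Again the other roots are roots of nonzero numbers.
\item If $b_2=w^2$, put $\omega=\pm w$ and solve
\[
\beta^2=b_1+b_2,\qquad(u+v)^2=\beta+\omega,\qquad(u-v)^2=\beta-\omega,
\]
where $\beta\ne0$. Then $2uv=\omega$ and $u^2+v^2=\beta$, so that $\pi(u,v)=b$.
\end{itemize}
In each case, continuous branches of the roots give $16$ local lifts. They are distinct when $w\ne0$, so every lift defined before the collision extends as exactly one of them.

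These local lifts are continuous in time and initial state. For a nearby solution that misses the collision, they are ordinary lifts through the covering. Covering $[-\delta,\delta]$ by finitely many intervals, we conclude that the end point of the lift starting in $\widetilde\cV$ depends continuously on the initial state in $B'$. This end point lies over $\cV$, whose sheets are open and disjoint. Since $B'$ is connected, the sheet is constant. \qed

\subsection{Proofs of Section~\ref{sec:main}}

\subsubsection{Proof of Theorem~\ref{theo:strict}}

Let $|K|\ge3$ and $c=c_K^-$. By Proposition~\ref{prop:exit}(a), it suffices to exclude $W(c_K^+)=W(c)$. Assume this equality, and label the bodies so that $1,2,3\in K$.

The point $b(c)$ is regular. Let $\cV$ be the open convex cone generated by a small ball around it. This cone consists of regular points, and its sheets are cones. Let $\widetilde\cV$ be one of them, and let $\widetilde b\in\widetilde\cV$ be the preimage of $b(c)$. The sets $i\widetilde\cV$ and $-i\widetilde\cV$ are also sheets over $\cV$. They are distinct, because they contain the distinct preimages $i\widetilde b$ and $-i\widetilde b$ of $b(c)$.

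Choose $\eta$ such that $|\xi-c|\le\eta$ implies $b(\xi)\in\cV$, and take $\delta$ from Proposition~\ref{prop:exit}(b). The path $\zeta_\pm(t)b(c)$ has the lift $\zeta_\pm(t)^{1/4}\,\widetilde b$, where we use the branch whose argument tends to $0$ as $t\to-\infty$. This argument tends to $\mp\pi/2$ as $t\to+\infty$. Fix $M$ so large that the lift lies in $\widetilde\cV$ at $t=-M$ and in $\mp i\widetilde\cV$ at $t=M$.

For each sign, let $q_n$ be the solutions given by Proposition~\ref{prop:exit}(b). Lift $b(q_n(t))$ on $[-\delta,\delta]$, starting in $\widetilde\cV$. For large $n$:
\begin{itemize}
\item on $[-\delta,-M\eps_n]$, the path stays in $\cV$, so the lift stays in $\widetilde\cV$;
\item on $[-M\eps_n,M\eps_n]$, after a positive rescaling, the path is uniformly close to $\zeta_\pm b(c)$, so the lift ends in $\mp i\widetilde\cV$;
\item on $[M\eps_n,\delta]$, the path stays in $\cV$, so the lift stays in $\mp i\widetilde\cV$.
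\end{itemize}
Letting $n\to\infty$ gives $|\xi^K-c|\le\eta$ for $\gamma$ at $t=\pm\delta$, and hence $b(\gamma(\pm\delta))\in\cV$. Proposition~\ref{prop:sheet} therefore applies. The initial states of both sequences eventually lie in the ball $B$, yet their lifts end in different sheets. This is a contradiction. \qed

\subsubsection{Proof of Theorem~\ref{theo:main}}

Theorem~\ref{theo:strict} applied to $\gamma(t)$ gives $W_K(c_K^+)>W_K(c_K^-)$. Applied to $\gamma(-t)$, it gives the opposite inequality. \qed

\subsubsection{Proof of Corollary~\ref{coro}}

\paragraph{Point $(a)$.}
Write $\gamma(t)=\rho(t)c$ for $t<0$, where $\rho>0$ solves the radial Kepler problem. Giving $\rho$ a small angular momentum produces solutions $\zeta(t)c$ without collision. As the angular momentum tends to zero, $\zeta$ converges to the Levi-Civita continuation of $\rho$, which is even in $t$. If $\gamma$ were forward stable, it would be even, so that $c_K^+=c_K^-$. This contradicts Theorem~\ref{theo:strict}.

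\paragraph{Point $(b)$.}
Suppose that $\gamma$ is regularizable in $\R^3$. Planar initial states near $z_0$ give planar solutions, which are bounded by stability. Outside the null set $E_1$ they exist on $[-T,T]$, by Proposition~\ref{prop:asym}(a). Hence $\gamma$ is a limit of planar solutions and is itself planar. Both stability properties then restrict to the plane, contrary to Theorem~\ref{theo:main}.

For $N=3$, a solution ending in triple collision has zero angular momentum and lies in a fixed plane in the frame of its centre of mass \cite{SM}. Since Definition~\ref{def:stable} is invariant under Galilean changes of frame, the last assertion follows. \qed

\end{document}
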